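# Algebraic K-theory of Lubin–Tate spectra and Galois forms of elliptic cohomology

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Two theorems explain how the algebraic $K$-theory of a field is related to topological $K$-theory. Suslin [Su84] showed that the $K(1)$-local $K$-theory of a separably closed field of characteristic different from $p$ is $KU^\wedge_p$. Thomason [Th85] showed that, for a reasonable field, one descends from the separable closure by taking homotopy fixed points of the absolute Galois group. The $K$-theory of a field is thus a form of topological $K$-theory, in the sense of Galois theory.

Baas, Dundas and Rognes [BDR04] proposed the $K$-theory $K(\mathcal V)$ of two-vector spaces as a form of elliptic cohomology. They used the word "form" in a weaker sense, for a theory that detects $v_2$-periodicity and nothing higher. Their conjecture that $K(\mathcal V)\simeq K(ku)$ was proved in [BDRR11]; see also [Os12]. They also suggested that an "algebraic closure" of $KU$ should have complex oriented $K$-theory [BDR04, 6.10]. Ausoni and Rognes [AR08] later conjectured, at every height $n$, that a suitable separable closure $\Omega_n$ should satisfy $L_{K(n+1)}K(\Omega_n)\simeq E_{n+1}$, where $E_{n+1}$ is the Lubin–Tate spectrum.

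Much has been learned since. There are calculations with finite coefficients for $ku$ and $BP\langle n\rangle$ [AR02], [Au10], [HRW22], [AK26], and a Lichtenbaum–Quillen theorem for $BP\langle n\rangle$ [HW22]. There are purity and descent theorems [LMMT24], [CMNN24], [BCSY23]. Yuan [Yu26] proved that $L_{K(n+1)}K(E_n)$ is nonzero, so by [BSY22] it maps to some Lubin–Tate spectrum of height $n+1$. To our knowledge, none of this work identifies the spectrum $L_{K(n+1)}K(E_n)$, or the Galois group that should govern it.

We do both, for every prime $p$ and every $n\ge1$. The function field of the Honda formal group of height $n+1$ is $F=\mathbb F_{p^{n+1}}((x))$, and the extended Morava stabilizer group $\mathbb G_{n+1}$ acts on it. Let $\Pi$ be the group of all extensions of these automorphisms to an algebraic closure of $F$. It acts on $E_{n+1}$ through $\mathbb G_{n+1}$. We construct an explicit surjection $\rho\colon\Pi\to\mathbb G_n$ and prove (theorem 7.2) that
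$$
L_{K(n+1)}K(E_n)\;\simeq\;E_{n+1}^{\,h\ker\rho}
$$
as commutative $\mathbb S$-algebras. More generally, $L_{K(n+1)}K(E_n^{hU})\simeq E_{n+1}^{\,h\rho^{-1}(U)}$ for every closed subgroup $U\subset\mathbb G_n$.

For $n=1$ the spectrum $E_2$ is the elliptic cohomology theory of a supersingular elliptic curve, and we obtain (theorem 7.4)
$$
L_{K(2)}K(\mathcal V)\simeq E_2^{h\Gamma},\qquad
1\to \operatorname{Gal}\bigl(F^{\mathrm{sep}}/F\bigr)\to\Gamma\to S\mathbb G_2\to1 ,
$$
where $S\mathbb G_2$ is the kernel of the determinant. So, $K(2)$-locally, the theory of two-vector bundles is a form of elliptic cohomology in the Galois-theoretic sense.

The proof constructs the separable closure as a cyclotomic spectrum $\mathcal T$, which plays the part of $THH(\Omega_n)$. We do not claim that $\mathcal T$ is the topological Hochschild homology of an $\mathbb S$-algebra, so it is in this modified sense that we prove the conjecture about $\Omega_n$. The functor
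$$
\overline K(R)=L_{K(n+1)}TC\bigl(\mathcal T\wedge THH(\tau_{\ge0}R)\bigr)
$$
behaves like the $K$-theory of $R$ after base change to a separable closure.

Several ideas come from earlier work. The model for $\mathcal T$ is $THH$ of a perfectoid ring [BMS19]. Connective covers of Tate constructions describe $THH(\mathbb F_p)$ in [NS18] and $THH(\mathbb Z)$ in [DR25]. Using the trace on a Tate construction to reach the next height is Yuan's idea [Yu26]. Our descent argument imitates Fontaine's theory of $(\varphi,\Gamma)$-modules. The field extension that defines $\rho$ was studied by Gross [Gr79] and Torii [To03]. It has recently been interpreted through the Fargues–Fontaine curve [B+26], but we shall not need that interpretation.

In §2 we define $\Pi$ and $\rho$ in terms of formal groups. In §3 we construct $\mathcal T$ and prove the analogue of Suslin's theorem, $\overline K(\mathbb S)\simeq E_{n+1}$. In §4 we prove the analogue of Thomason's theorem, which recovers $L_{K(n+1)}K(R)$ from the action of $\Pi$ on $\overline K(R)$.

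In §5 we show that $\overline K$ inverts $K(n)$-equivalences. In §6 we compute $\overline K(E_n)$, by comparing two Frobenius maps on $\mathcal T$. In §7 we assemble these results and return to two-vector spaces.

## 2. The Galois group

Fix a prime $p$ and $n\ge1$. Put $h=n+1$, $q=p^h$, $k=\mathbb F_q$ and $L=L_{K(h)}$. Spectra are $p$-local, and constructions are $\infty$-categorical. An $\mathbb S$-algebra is an associative ring spectrum, and "commutative" means $E_\infty$. We write $T(r)$ for a height $r$ telescope. A module over a complex orientable $\mathbb S$-algebra is $T(r)$-acyclic if and only if it is $K(r)$-acyclic [Ho95, §1].

To a perfect $\mathbb F_p$-algebra $k'$ with a formal group $H'$ of exact height $r$ there is associated a commutative $\mathbb S$-algebra $E(k',H')$. It has the following *universal property* [Lu18, 5.0.2]. For a $K(r)$-local, complex periodic, commutative $\mathbb S$-algebra $R$, the space of maps $E(k',H')\to R$ is the set of morphisms from $(k',H')$ to $\pi_0(R)/I_r$ with its formal group. Here $I_r$ is the Landweber ideal. In particular, a diagram of Lubin–Tate spectra is determined by the underlying diagram of pairs.

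Let $H_r$ be the Honda formal group law, with $[p](y)=y^{p^r}$. Let $E_r=E(\mathbb F_{p^r},H_r)$, with automorphism group $\mathbb G_r=\mathbb G_r^0\rtimes\operatorname{Gal}(\mathbb F_{p^r}/\mathbb F_p)$. We abbreviate $E=E_h$, so that
$$
\pi_*E=\mathbb W(k)[[u_1,\dots,u_n]][u^{\pm1}],\qquad |u|=2 .
$$
Its formal group law $\mathcal G$ has
$$
[p](y)=py+_{\mathcal G}u_1y^p+_{\mathcal G}\dots+_{\mathcal G}u_ny^{p^n}+_{\mathcal G}y^q .
$$
Put $\mathfrak m=(p,u_1,\dots,u_n)$ and $I=(p,u_1,\dots,u_{n-1})$. For a module spectrum $Y$, we write $Y/\mathfrak m$ for the iterated cofiber of these generators. Continuous functions are denoted by $\operatorname{Cont}(-,-)$.

**Definition 2.1.** Let $\Gamma$ be a profinite group with a continuous homomorphism to $\mathbb G_h$. Its action on $(k,H_h)$ defines a cosimplicial pair, and we set
$$
E^{h\Gamma}=\operatorname{Tot}E\bigl(\operatorname{Cont}(\Gamma^\bullet,k),H_h\bigr).
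$$
The associated spectral sequence is $H^s_c(\Gamma;\pi_tE)\Rightarrow\pi_{t-s}E^{h\Gamma}$.

An element $g\in\mathbb G_h$ acts on $E^0(\mathbb CP^\infty)=\pi_0E[[x]]$. It sends $x$ to $t_g(x)$, where $t_g\colon\mathcal G\to g_*\mathcal G$ is an isomorphism. Reducing modulo $\mathfrak m$, we get a faithful action on $F=k((x))$. Let $C$ be the completion of an algebraic closure of $F$, with ring of integers $O_C$. Let $G_F$ be the absolute Galois group of $F$.

**Definition 2.2.** Let $\Pi$ be the group of continuous automorphisms of $C$ that restrict to an element of $\mathbb G_h$ on $F$. We give it the topology of pointwise convergence.

**Lemma 2.3.** *The group $\Pi$ is profinite and acts continuously on $O_C$. There is an extension $1\to G_F\to\Pi\to\mathbb G_h\to1$.*

*Proof.* Each element of $\mathbb G_h$ extends isometrically to the algebraic closure, hence to $C$. This gives the extension.

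Let $a$ be a root of a monic polynomial of degree $d$ over $k[[x]]$. There are finitely many such polynomials modulo $x^{rd}$. If two of them are congruent, each root of one is congruent modulo $x^r$ to a root of the other. So the orbit of $a$ is finite modulo $x^r$, and all orbits in $O_C/x^r$ are finite. This embeds $\Pi$ in a product of finite symmetric groups. The image is closed because $\mathbb G_h$ is compact. ∎

Let $A=\pi_0E(O_C,H_h)=\mathbb W(O_C)[[u_1,\dots,u_n]]$. Let $\varphi$ be its $\pi_0E$-linear automorphism induced by the $q$-th power map of $O_C$. The map $y\mapsto\varphi^{-1}[p](y)$ is an $\mathfrak m$-adic contraction on the set of lifts of $x$. Hence there is a unique $\tilde x\in A$ with
$$
\tilde x\equiv x\bmod\mathfrak m,\qquad\varphi(\tilde x)=[p](\tilde x).
$$
Put $\xi=[p](\tilde x)/\tilde x$. It is congruent to $x^{q-1}$ modulo $\mathfrak m$.

**Lemma 2.4.** *In $A/I=O_C[[u_n]]$, the element $\xi$ is a unit multiple of $\tilde x^{p^n-1}(u_n-\varpi)$, where $|\varpi|=|x|^{q-p^n}$. The quotient map $\theta\colon A\to A/(I,u_n-\varpi)=O_C$ satisfies $|\theta(\tilde x)|=|x|$.*

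*Proof.* Modulo $I$, the formula for $[p](y)$ gives $\xi=\tilde x^{p^n-1}(wu_n+\tilde x^{q-p^n})$ with $w$ a unit. The element $\tilde x^{q-p^n}$ is a $p$-th power. So the second factor, as a series in $u_n$, has constant term $x^{q-p^n}$ and a unit as linear coefficient. Weierstrass preparation gives $\varpi$. The last claim follows because $\theta$ annihilates the second factor. ∎

The law $\mathcal G_\varpi=\theta_*\mathcal G$ is defined over $k[[\varpi]]$ and has height $n$ over $C$. Let $\mathcal J$ be the set of pairs $(i,\alpha)$, where $i\colon\mathbb F_{p^n}\to C$ is an embedding and $\alpha\colon\mathcal G_\varpi\to H_n$ is an isomorphism over $C$. By Lazard's theorem $\mathcal J$ is a right $\mathbb G_n$-torsor. We give it the topology of coefficientwise convergence.

An element $\gamma\in\Pi$ over $g\in\mathbb G_h$ acts on $A$, through $\gamma$ on $O_C$ and $g$ on $\pi_0E$. The uniqueness of $\tilde x$ gives $\gamma(\tilde x)=t_g(\tilde x)$. Hence $\gamma$ preserves the ideals $I$, $(\tilde x)$ and $(\xi)$, and $\theta$ is equivariant. We obtain a continuous action on $\mathcal J$,
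$$
\gamma\cdot(i,\alpha)=(\gamma i,\ \gamma_*\alpha\circ\theta_*t_g),
$$
which commutes with that of $\mathbb G_n$.

**Definition 2.5.** Choose $\iota_0\in\mathcal J$. The continuous homomorphism $\rho\colon\Pi\to\mathbb G_n$ is defined by $\gamma\cdot\iota_0=\iota_0\cdot\rho(\gamma)$.

**Lemma 2.6.** *The subgroup $\rho(G_F)$ contains the commutator subgroup of $\mathbb G_n$, and maps onto $\operatorname{Gal}(\mathbb F_{p^n}/\mathbb F_p)$.*

*Proof.* The second claim holds because $k\cap\mathbb F_{p^n}=\mathbb F_p$.

Put $x_j=\theta(\varphi^{-j}\tilde x)$. Then $[p](x_0)=0$ and $[p](x_{j+1})=x_j$ in $\mathcal G_\varpi$. Moreover $x_j\equiv x^{1/q^j}$ modulo $\varpi$, so $x=\lim_j x_j^{q^j}$. Thus $C$ is also the completed algebraic closure of $k((\varpi))$. Let $G'$ be the absolute Galois group of that field.

The $p$-series of $\mathcal G_\varpi$ is a series in $y^{p^n}$ of Weierstrass degree $q$ in $y$. It therefore has at most $p$ roots in the maximal ideal of $O_C$, and the groups of $p^j$-torsion points are cyclic. So commutators in $G'$ fix every $x_j$. They then fix $x$, and lie in $G_F$.

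Gross [Gr79, 3.5] proves that the coefficients of $\alpha$ generate a totally ramified Galois extension of $(k\mathbb F_{p^n})((\varpi))$ with group $\mathbb G_n^0$; see also [To03, §2.3]. Hence $G'$ acts transitively on $\mathcal J$, through a surjection $G'\to\mathbb G_n$. This surjection agrees with $\rho$ on $G'\cap G_F$, which proves the first claim. ∎

## 3. A separably closed cyclotomic spectrum

Let $\mathbb T$ be the circle group. By a cyclotomic spectrum we mean a *connective* spectrum $Y$ with a $\mathbb T$-action and an equivariant map $\varphi_Y\colon Y\to Y^{tC_p}$. Put $D(Y)=L(Y^{h\mathbb T})$. We use three general results.

**(a)** $LTC(Y)$ is the fiber of $\varphi_Y-\mathrm{can}\colon D(Y)\to D(Y^{tC_p})$, and the fiber of $\mathrm{can}$ is $L\Sigma Y_{h\mathbb T}$ [NS18, I.4.3, II.4.2, II.4.10]. If $Y$ is $K(h)$-acyclic, then $\mathrm{can}$ is invertible. In that case $LTC(Y)$ is the fiber of $1-\varphi$ on $D(Y)$, where $\varphi=\mathrm{can}^{-1}\varphi_Y$.

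**(b)** The functor $TC/p$ preserves colimits of cyclotomic spectra [CMM21, §2]. So $LTC$ preserves them, as a functor to $K(h)$-local spectra.

**(c)** A map of $\mathbb S$-algebras that is a $T(n)$-equivalence and a $T(h)$-equivalence induces a $T(h)$-equivalence on $K$-theory. Moreover $LK(R)\simeq LTC(\tau_{\ge0}R)$ for every $\mathbb S$-algebra $R$. See [LMMT24, purity theorem and 4.30] and [CMNN24].

To keep track of continuity, we construct $\mathcal T$ in families.

**Definition 3.1.** A *perfect datum* consists of a pair $(k',H_h)$, with $k'=\operatorname{Cont}(Z,k)$ for a profinite set $Z$, and a perfect $k'[[x]]$-algebra $O$ that is $x$-adically complete and $x$-torsion free. Here $k'[[x]]$ is the ring of functions on the formal group. A morphism is a morphism of pairs, which may change the coordinate, together with a compatible map of the algebras $O$.

We denote a datum by $O$. Examples are $O_C$, the rings $\operatorname{Cont}(Z,O_C)$, and the completed perfection $O_0$ of $k[[x]]$. The action of $\Pi$ gives a cosimplicial datum $\operatorname{Cont}(\Pi^\bullet,O_C)$.

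Given a datum, let $E'=E(k',H_h)$. The $p$-th power map of $\mathbb T$ induces an endomorphism $\varphi$ of $E'^{B\mathbb T}$. On $\pi_0/\mathfrak m=k'[[x]]$ it is the $q$-th power map. So the $K(h)$-local colimit along $\varphi$ is the Lubin–Tate spectrum of the perfection of $k'[[x]]$. The universal property then gives a natural map $E'^{B\mathbb T}\to E(O,H_h)$. It intertwines $\varphi$ with the automorphism $\varphi$ induced by the $q$-th power map of $O$.

Take connective covers of this map and of the augmentation $E'^{B\mathbb T}\to E'$, and write the result as
$$
e'\longleftarrow P\longrightarrow P_O .
$$
We write $e$ for $e'$ when $k'=k$. Put $A_O=\pi_0P_O$. Let $\tilde x\in A_O$ be the image of $x$, and let $\xi=[p](\tilde x)/\tilde x$. For $O=O_C$ this agrees with §2, by the uniqueness of $\tilde x$.

Give all three spectra the trivial $\mathbb T$-action. Give $e'$ the Frobenius $e'\to e'^{hC_p}\to e'^{tC_p}$. Give $P$ and $P_O$ the corresponding maps precomposed with $\varphi$. Regard $P\to e'$ as the equivariant map adjoint to $P=\tau_{\ge0}(e'^{h\mathbb T})\to e'^{h\mathbb T}$. It is cyclotomic, because the map $e'^{h\mathbb T}\to(e'^{hC_p})^{h(\mathbb T/C_p)}=e'^{h\mathbb T}$ is $\varphi$.

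**Definition 3.2.** Let $e_O=e'\wedge_PP_O$, a commutative algebra in cyclotomic spectra, and let
$$
\mathcal T_O=\tau_{\ge0}\bigl(e_O^{tC_p}\bigr).
$$
The Frobenius of $e_O$ lifts to a map $j\colon e_O\to\mathcal T_O$. The Frobenius of $\mathcal T_O$ is the composite
$$
c\colon\mathcal T_O\to e_O^{tC_p}\xrightarrow{\,j^{tC_p}}\mathcal T_O^{tC_p},
$$
and this makes $j$ cyclotomic. Let $s\colon P_O\to\mathcal T_O$ be the cyclotomic $e'$-algebra map obtained by composing $\varphi^{-1}$, the map $P_O\to e_O$, and $j$. Put $\mathcal T=\mathcal T_{O_C}$.

**Lemma 3.3.** *We have $\pi_*e_O=(A_O/\tilde x)[u]$ and $\pi_*\mathcal T_O=(A_O/\xi)[\mu]$, with $|\mu|=2$. The map $s$ is the quotient map on $\pi_0$, and $s(u)=\tilde x\mu$. The spectrum $\mathcal T_O$ is $K(h)$-acyclic, and $s$ induces a $\varphi$-equivariant isomorphism*
$$
O[1/x][u^{\pm1}]\cong\pi_*\bigl(D(\mathcal T_O)/\mathfrak m\bigr).
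$$

*Proof.* Modulo $\mathfrak m$ the elements $\tilde x$ and $\xi$ are nonzero divisors. By $\mathfrak m$-adic completeness they are nonzero divisors in $A_O$. Since $e'=P/x$, this gives $\pi_*e_O$.

The Tate spectral sequence for $e_O^{t\mathbb T}$ collapses by evenness. The map $P_O\to e_O^{h\mathbb T}$ sends $\tilde x$ to $ut$, where $t\in\pi_{-2}$ is the orientation class. Comparing the $\tilde x$-adic filtration with the Tate filtration gives $\pi_*e_O^{t\mathbb T}=A_O[t^{\pm1}]$. The spectrum $e_O^{tC_p}$ is the quotient by $[p](t)=t\xi$. This gives $\pi_*\mathcal T_O$, with $\mu=t^{-1}$.

Since $P_O\to e_O$ is cyclotomic, the map $P_O\to\mathcal T_O^{h\mathbb T}\to e_O^{t\mathbb T}$ induced by $s$ is the map to the Tate construction just used. This identifies $s$ on homotopy groups.

The element $u=x\mu$ is nilpotent on $\pi_*(\mathcal T_O/\mathfrak m)=(O/x^{q-1})[\mu]$, so $\mathcal T_O$ is $K(h)$-acyclic. Finally, the fiber of $\mathcal T_O^{h\mathbb T}\to e_O^{t\mathbb T}$ is bounded above. So $\pi_*(D(\mathcal T_O)/\mathfrak m)$ is obtained from $O[t^{\pm1}]$ by inverting $u=x/t$. ∎

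**Definition 3.4.** For a cyclotomic spectrum $X$, put $S_O(X)=LTC(\mathcal T_O\wedge X)$ and $S(X)=S_{O_C}(X)$. For an $\mathbb S$-algebra $R$, put
$$
\overline K(R)=S\bigl(THH(\tau_{\ge0}R)\bigr),\qquad
\overline K{}^\bullet(R)=S_{\operatorname{Cont}(\Pi^\bullet,O_C)}\bigl(THH(\tau_{\ge0}R)\bigr).
$$

The functor $\overline K$ is lax symmetric monoidal. It preserves finite products, filtered colimits, and geometric realizations of connective algebras, by (b).

The functor $O\mapsto S_O(X)$ preserves finite products. By lemma 3.3 and (b), it also takes a filtered system with $\operatorname{colim}O_i/x\cong O/x$ to a $K(h)$-local colimit. Let $W$ be a finite spectrum of type $h$, or a wedge of suspensions of $E/\mathfrak m$. It follows that
$$
W_*S_{\operatorname{Cont}(Z,O)}(X)\cong\operatorname{Cont}\bigl(Z,W_*S_O(X)\bigr).
$$
In particular $W_*\overline K(R)$ is a discrete $\Pi$-module, and $W_*\overline K{}^\bullet(R)$ is its continuous cochain complex.

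**Theorem 3.5.** *The cyclotomic map $e\to\mathcal T$ induces a $\Pi$-equivariant equivalence of commutative $\mathbb S$-algebras*
$$
E_{n+1}\simeq L_{K(n+1)}TC(\mathcal T)=\overline K(\mathbb S).
$$

*Proof.* The cyclotomic structure on $e$ is trivial, so the map is adjoint to a map $e\to TC(\mathcal T)$. On $\pi_*(D(\mathcal T)/\mathfrak m)=C[u^{\pm1}]$, the operator $1-\varphi$ sends $au^i$ to $(a-a^q)u^i$. It is surjective with kernel $k[u^{\pm1}]$. Now apply (a). ∎

## 4. Descent from the separable closure

**Lemma 4.1.** *Let $f\colon Y\to Y'$ be a map of $K(h)$-acyclic cyclotomic spectra. Suppose there is an equivariant map $g\colon Y'\to Y^{tC_p}$ with $gf\simeq\varphi_Y$ and $f^{tC_p}g\simeq\varphi_{Y'}$. Then $LTC(f)$ is an equivalence.*

*Proof.* The map $g$ induces a map $D(Y')\to D(Y)$ whose two composites with $D(f)$ are the operators $\varphi$. So $\varphi$ vanishes on the kernel and cokernel of $\pi_*D(f)$. It is therefore nilpotent on the homotopy groups of the cofiber of $D(f)$, and $1-\varphi$ is invertible there. ∎

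**Lemma 4.2.** *Let $X$ be a $K(h)$-acyclic cyclotomic spectrum. Then $LTC(e_O\wedge X)\to S_O(X)$ is an equivalence for every $O$, and so is $L(E\wedge TC(X))\to LTC(e_{O_0}\wedge X)$.*

*Proof.* For the first map, apply lemma 4.1 with $g$ the composite
$$
\mathcal T_O\wedge X\to e_O^{tC_p}\wedge X^{tC_p}\to(e_O\wedge X)^{tC_p}.
$$

For the second, (b) gives $L(E\wedge TC(X))\simeq LTC(e\wedge X)$. Modulo $\mathfrak m$, the spectrum $e_{O_0}\wedge X$ is the colimit of a sequence that starts with $e\wedge X$ and has steps $Y\to Y\wedge_{P,\varphi}P$. The map $\varphi_Y$ is $\varphi$-semilinear over $P$, so it extends to a map $g\colon Y\wedge_{P,\varphi}P\to Y^{tC_p}$. This $g$ satisfies the hypotheses of lemma 4.1. Pass to the colimit using (b). ∎

**Theorem 4.3.** *For every $K(n+1)$-acyclic $\mathbb S$-algebra $R$ there is a natural equivalence*
$$
L_{K(n+1)}K(R)\simeq\operatorname{Tot}\overline K{}^\bullet(R).
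$$
*It is multiplicative when $R$ is commutative.*

*Proof.* Put $X=THH(\tau_{\ge0}R)$, which is $K(h)$-acyclic. By (c), we must show that the unit map $LTC(X)\to\operatorname{Tot}\overline K{}^\bullet(R)$ is an equivalence. Let $W$ be a wedge of suspensions of the $E$-module $E/\mathfrak m$. Let $S^\bullet_F=S_{\operatorname{Cont}(G_F^\bullet,O_C)}(X)$, a cosimplicial $E$-module.

*Step 1: the map $W\wedge TC(X)\to\operatorname{Tot}(W\wedge_ES_F^\bullet)$ is an equivalence.*

Write $D_O=D(e_O\wedge X)$. Let $F'/F$ be a finite Galois extension with group $Q$, and let $O'$ be the completed perfection of its ring of integers. Choose an integral element $a\in F'$ that generates a normal basis. Its conjugates define an injection $\bigoplus_QO_0\to O'$, whose cokernel is annihilated by the discriminant of the basis.

The Teichmüller lifts of these conjugates define a map $\bigvee_QP_{O_0}\to P_{O'}$. Let $P'$ be its cofiber. A power of $x$ annihilates $\pi_*(P'/\mathfrak m)$. Since $\pi_*P$ has finite global dimension, a higher power of $x$ is null on the $P$-module $P'/\mathfrak m$.

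Hence $x$ is nilpotent on $D(Y)/\mathfrak m$, where $Y=(e\wedge X)\wedge_PP'$. But $x=ut$ is also invertible on $D(Y)$, since the cofiber of $t$ is $LY=0$. Thus $D(Y)=0$, and
$$
\textstyle\bigvee_QD_{O_0}\simeq D_{O'} .
$$

So $\pi_*(W\wedge_ED_{O'})$ is a sum of copies of $\pi_*(W\wedge_ED_{O_0})$, permuted simply transitively by $Q$. The sum of the Teichmüller lifts lies in $A_{O_0}$ and is nonzero modulo $\mathfrak m$, so it acts invertibly on $D_{O_0}$. It follows that the augmented cochain complex
$$
0\to\pi_*(W\wedge_ED_{O_0})\to\operatorname{Cont}\bigl(Q^\bullet,\pi_*(W\wedge_ED_{O'})\bigr)
$$
is exact.

The complex remains exact in the colimit over $F'$. The corresponding colimit of cosimplicial spectra therefore has totalization $W\wedge_ED_{O_0}$. Now take fibers of $1-\varphi$. By (a), lemma 4.2 and the continuity of $S_O$ in $O$, this proves step 1.

*Step 2: the map $W\wedge\overline K{}^\bullet(R)\to W\wedge_ES_F^\bullet$ is an equivalence on totalizations.*

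This map is given by restriction to $G_F$, followed by passage to the smash product over $E$. The idempotents of $\pi_0L(E\wedge E)=\operatorname{Cont}(\mathbb G_h,\pi_0E)$ act on $W_*\overline K(R)$. They exhibit it as the sections of a $\Pi$-equivariant sheaf on $\mathbb G_h=\Pi/G_F$, whose stalk at the identity is $\pi_*(W\wedge_E\overline K(R))$.

The discrete $\Pi$-module $W_*\overline K(R)$ is therefore coinduced from that stalk. By Shapiro's lemma our map is an isomorphism on the $E_2$-terms of the totalization spectral sequences. This proves step 2.

*Step 3.* The spectra $W$ for which $W\wedge LTC(X)\to\operatorname{Tot}(W\wedge\overline K{}^\bullet(R))$ is an equivalence form a thick subcategory. By steps 1 and 2 it contains $E/\mathfrak m\wedge Y$ for every spectrum $Y$.

Let $V$ be a finite spectrum of type $h$. The Hopkins–Ravenel theorem [Ra92, Ch. 8] places $L_h\mathbb S$ in the thick ideal generated by $E$. So $L_hV$ lies in the thick ideal generated by $E/\mathfrak m$, and hence in our subcategory. The unit map thus becomes an equivalence after smashing with $V$. Its source and target are $K(h)$-local, so it is an equivalence. ∎

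## 5. Purity

Let $\mathbb S\langle M\rangle$ be the free $\mathbb S$-algebra on a spectrum $M$, and let $R\langle M\rangle$ be its coproduct with $R$. We grade these by giving $M$ weight one. For connective $R$ and $M$ there is a standard splitting
$$
THH(R\langle M\rangle)\simeq THH(R)\vee Y(M),\qquad
Y(M)=\bigvee_{m\ge1}\mathbb T_+\wedge_{C_m}(R\wedge M)^{\wedge m}.
$$

To see this, note that edgewise subdivision gives a natural map from the $m$-th summand to the part of weight $m$. When $M$ is a wedge of copies of $\mathbb S$, and $R$ is free on such a wedge, this map is an equivalence: the cyclic bar construction of a free monoid splits according to cyclic words. The general case follows by sifted colimits. The summand $Y(M)$ is cyclotomic, being the fiber of the augmentation.

**Proposition 5.1.** *If $R$ and $M$ are connective and $M$ is $K(n)$-acyclic, then $\overline K(R)\to\overline K(R\langle M\rangle)$ is an equivalence.*

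*Proof.* We first express a norm element as a trace; compare [LM12]. Let $W$ be a connective spectrum and $f\in\pi_0W$. Let $\widetilde K(W)$ be the fiber of
$$
K\bigl(\mathbb S\langle W\rangle[(1-f)^{-1}]\bigr)\to K(\mathbb S),
$$
where the inverse is adjoined universally. This construction preserves filtered colimits of pairs $(W,f)$. Pushouts of algebras preserve homology equivalences. So by (c), $\widetilde K(W)$ is $T(h)$-acyclic if $W$ is $T(n)$-acyclic and $T(h)$-acyclic.

The localized algebra maps to the quotient of $\mathbb S\langle W\rangle$ by the weights above $m$. Apply the trace to $THH^{h\mathbb T}$ of that quotient, and project to weight $m$. Since $(\mathbb T_+\wedge_{C_m}W^{\wedge m})^{h\mathbb T}\simeq\Sigma(W^{\wedge m})^{hC_m}$, we get a natural map
$$
\Sigma^{-1}\widetilde K(W)\to\mathcal N(W)=\prod_{m\ge1}(W^{\wedge m})^{hC_m}.
$$

Let $\nu(f)\in\pi_0\mathcal N(W)$ be the image of the class of the unit $1-f$. By naturality $\nu(f)=(w_m\cdot f^{\wedge m})_m$, for universal elements $w_m\in\pi_0\mathbb S^{hC_m}$. The Dennis trace of $1-z$ is
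$$
(1-z)^{-1}d(1-z)=-\sum_m z^{m-1}dz ,
$$
and $z^{m-1}dz$ generates $H_1(\mathbb T/C_m)$. So $w_m$ has underlying degree $\pm1$, and is a unit.

Now write $M$ as a filtered colimit of connective finite spectra $M_i$. Fix $i$. For $l\ge i$ put
$$
W_l=\tau_{\ge0}\bigl(\mathcal T\wedge\operatorname{map}(M_i,M_l)\bigr),
$$
and let $f_l\in\pi_0W_l$ be given by the transition map. The colimit of the $W_l$ is $T(h)$-acyclic by lemma 3.3. It is $T(n)$-acyclic because $\mathcal T$ is complex orientable and $M$ is $K(n)$-acyclic.

Let $V$ be a finite spectrum of type $h$, with $v_h$-self map $v$. The colimit of the $\widetilde K(W_l)$ is $T(h)$-acyclic and $V$ is compact. So for some $l$ the map $V\wedge\nu(f_l)\colon V\to V\wedge\mathcal N(W_l)$ is annihilated by a power of $v$.

Since $\mathcal T$ is commutative, its identity extends to a $C_m$-equivariant algebra map $\mathcal T^{\wedge m}\to\mathcal T$. Here $C_m$ acts on the target through $\mathbb T$. Using these maps, and inducing from $C_m$ to $\mathbb T$, we obtain a pairing
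$$
\mathcal N(W_l)\wedge(\mathcal T\wedge Y(M_i))^{h\mathbb T}\to(\mathcal T\wedge Y(M_l))^{h\mathbb T}.
$$
Under it, $\nu(f_l)$ acts as the transition map composed with the automorphism given by the $w_m$.

The transition map therefore vanishes on $v^{-1}V$-homology. Both spectra are $e$-modules, so this says that it vanishes on $V_*D(\mathcal T\wedge Y(-))$. Hence $\operatorname{colim}_iV_*D(\mathcal T\wedge Y(M_i))=0$. By (a) we get $\operatorname{colim}_iV_*S(Y(M_i))=0$, and by (b) we conclude that $S(Y(M))=0$. ∎

**Corollary 5.2.** *Let $R$ be a connective $\mathbb S$-algebra.*

1. *Let $M\to R$ be a map from a connective $K(n)$-acyclic spectrum. Then $\overline K$ inverts the map from $R$ to the pushout of $R\leftarrow\mathbb S\langle M\rangle\to\mathbb S$.*
2. *If $R$ is $K(n)$-acyclic, then $\overline K(R)=0$.*
3. *Let $\epsilon\in\pi_0R$ be an idempotent such that $R\epsilon\wedge_{\epsilon R\epsilon}\epsilon R\to R$ is a $K(n)$-equivalence. Then $\overline K(\epsilon R\epsilon)\to\overline K(R)$ is an equivalence.*

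*Proof.* The pushout in (1) is the realization of a bar construction with terms $R\langle M^{\vee r}\rangle$, so proposition 5.1 applies. For (2), apply (1) to the identity map of $R$. The pushout is then the zero algebra.

In (3), the quotient of $\operatorname{Perf}(R)$ by $\operatorname{Perf}(\epsilon R\epsilon)$ is generated by the image of $R$. Its endomorphism algebra is the cofiber of the given map, which is connective and $K(n)$-acyclic. Apply (2) and the localization theorem for $THH$ [BM12]. ∎

**Theorem 5.3.** *The functor $\overline K$ inverts $K(n)$-equivalences of $\mathbb S$-algebras.*

*Proof.* Since $n\ge1$, connective covers are $K(n)$-equivalences. So it suffices to consider a $K(n)$-equivalence $R\to R'$ of connective algebras.

Let $M$ be the connective cover of its fiber. The map factors through the pushout in corollary 5.2(1). The bar construction shows that this pushout is again $K(n)$-equivalent to $R'$, and $M$ maps trivially to the new fiber. Repeat this and pass to the colimit. We are reduced to the case where $R$ is the union of those components of $R'$ that lie in a subring $\pi_0R\subset\pi_0R'$.

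Let $\Lambda\subset M_2(R')$ be the union of the components in the subring
$$
\begin{pmatrix}\pi_0R'&0\\ \pi_0R'&\pi_0R\end{pmatrix}.
$$
The inclusion is a $K(n)$-equivalence. So both diagonal idempotents satisfy the hypothesis of corollary 5.2(3), in $\Lambda$ and in $M_2(R')$. The first corner shows that $\overline K$ inverts $\Lambda\to M_2(R')$. The second corner then shows that it inverts $R\to R'$. ∎

## 6. Splitting the Lubin–Tate extension

By lemmas 2.4 and 3.3, inverting $v_n=u_n(\tilde x\mu)^{p^n-1}$ in $\pi_*(\mathcal T/I)$ gives $C[\mu^{\pm1}]$. So $L_{K(n)}\mathcal T$ is even periodic, with $\pi_0/I=C$ and formal group law $\mathcal G_\varpi$.

By the universal property, $\mathcal J$ is the space of commutative $\mathbb S$-algebra maps $\iota\colon E_n\to L_{K(n)}\mathcal T$. The pair $(i,\alpha)$ corresponds to the map that, modulo $I$, takes the coordinate of $E_n$ to $\alpha(y)$. Here $y\in e^0(\mathbb CP^\infty)$ is the coordinate of $\mathcal G$. This identification respects the actions of $\Pi$ and $\mathbb G_n$.

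Recall that $THH(R)$ is the free commutative $\mathbb S$-algebra with $\mathbb T$-action on a commutative $\mathbb S$-algebra $R$ [NS18, IV.2.2]. If $R$ has a $\mathbb T$-action, we therefore have an equivariant retraction $a_R\colon THH(R)\to R$. Define
$$
\psi_R\colon R\to THH(R)\xrightarrow{\ \varphi\ }THH(R)^{tC_p}\xrightarrow{\,a_R^{tC_p}}R^{tC_p}.
$$
This is natural for equivariant maps. For the trivial action it is the Tate-valued Frobenius. On degree zero cohomology it is then the total power operation, followed by $R^{hC_p}\to R^{tC_p}$ [NS18, IV.1–2].

We now have two maps $c,\psi\colon\mathcal T\to\mathcal T^{tC_p}$. They are different, but they agree on $E_n$. The proof uses Ando's view of power operations as isogenies [An95].

**Proposition 6.1.** *For every $\iota\in\mathcal J$, the maps $c\iota$ and $\psi\iota$ from $E_n$ to $L_{K(n)}(\mathcal T^{tC_p})$ are homotopic as maps of commutative $\mathbb S$-algebras.*

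*Proof.* Let $C'=\pi_0L_{K(n)}(\mathcal T^{tC_p})/I_n$. We may assume $C'\ne0$. Then $c$ and $\psi$ induce injections $C\to C'$. By the universal property, it suffices to compare the two morphisms of pairs.

We first compare the ring homomorphisms. The total power operation $A\to P_{O_C}^0(BC_p)=A[[z]]/[p](z)$ is multiplicative, and is the $p$-th power map modulo $z$. A Teichmüller element $[b]$ has all $p$-power roots, and the target is $(p,z)$-adically separated. So the operation sends $[b]$ to $[b]^p$. On the other hand $\varphi[b]=[b]^q$. Since $s$ is equivariant and cyclotomic, we obtain
$$
c(b)=\psi(b)^{p^n}\qquad\text{for all }b\in C. \tag{$*$}
$$

Next we compare coordinates. The total power operation on $y$ lies in
$$
e^0(BC_p\times\mathbb CP^\infty)=\bigl(\pi_0E[[x]]/[p](x)\bigr)[[y]],
$$
and is congruent to $y^p$ modulo $x$. Map its coefficients to $\pi_0e^{tC_p}$, then to $\pi_0\mathcal T=A/\xi$, and then to $O_C$ by $\theta$. This gives a series $\beta(y)\in O_C[[y]]$. By lemma 2.4, $\beta(y)\equiv y^p$ modulo $x$. In the same way the total power operation gives a ring homomorphism $\psi_0\colon\pi_0E\to O_C$.

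Since $\psi_e$ is a ring map, $\beta$ is a homomorphism $\mathcal G_\varpi\to\psi_{0*}\mathcal G$. By the naturality of $\psi$ and the definition of $c$, we have
$$
\psi\theta=c\psi_0\ \text{ on }\pi_0E,\qquad\psi(y)=(c_*\beta)(c(y)).
$$
The first equation and $(*)$ give $\psi_0(r)^{p^n}=\theta(r)$ for $r\in\pi_0E$. Hence $\beta(y)^{p^n}$ is an endomorphism of $\mathcal G_\varpi$. We claim that
$$
\beta(y)^{p^n}=[p](y). \tag{$**$}
$$

Both sides are congruent to $y^q$ modulo $x$. So their formal difference $d(y)$ is an endomorphism with coefficients in $xO_C$. Suppose its coefficients lie in $x^rO_C$, with $r\ge1$. The series $[p]$ has no linear term in characteristic $p$, so
$$
d(y^q)\equiv d([p](y))=[p](d(y))\equiv0\mod x^{r+1}.
$$
By induction $d=0$, which proves $(**)$.

Now let $\iota=(i,\alpha)$. By $(*)$ we have $ci=\psi i$, since the $p^n$-th power map is the identity on $\mathbb F_{p^n}$. Let $\alpha'$ be obtained from $\alpha$ by taking $p^n$-th roots of the coefficients. In the coordinate $c(y)$, the map $c\iota$ is given by the series $c_*\alpha$, and $\psi\iota$ by the series $\psi_*\alpha\circ c_*\beta=c_*(\alpha'\circ\beta)$. Finally,
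$$
\alpha'(\beta(y))^{p^n}=\alpha\bigl(\beta(y)^{p^n}\bigr)=\alpha([p](y))=[p]_{H_n}(\alpha(y))=\alpha(y)^{p^n}.
$$
Thus $\alpha'\circ\beta=\alpha$. ∎

Let $N\subset\mathbb G_n$ be an open normal subgroup. Put $Q=\mathbb G_n/N$ and $B=E_n^{hN}$. Then $L_{K(n)}\mathbb S\to B$ is a $K(n)$-local $Q$-Galois extension [DH04], [Ro08, 5.4.4]. In particular $B$ is $K(n)$-locally dualizable, and $L_{K(n)}(B\wedge B)\simeq\prod_QB$.

**Proposition 6.2.** *There are orthogonal idempotents $\delta_\iota\in\pi_0\overline K(B)$, indexed by $\iota\in\mathcal J/N$, with sum $1$. They are permuted by $\Pi$ and $Q$ according to the actions on $\mathcal J/N$, and they are compatible with refinement of $N$.*

*Proof.* Put $b=\tau_{\ge0}B$ and $X=THH(b)$. Let $R$ be $\mathcal T$ or $\mathcal T^{tC_p}$, and let $\iota\colon B\to L_{K(n)}R$ be a map of commutative $\mathbb S$-algebras. Pushing the diagonal idempotent of $L_{K(n)}(B\wedge B)$ forward along $\iota$, we get an idempotent in $\pi_0L_{K(n)}(R\wedge b)$.

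The algebra $R$ is complex orientable and $K(h)$-acyclic. So $R\wedge b\to L_{K(n)}(R\wedge b)$ is a $T(n)$-equivalence between $T(h)$-acyclic algebras. By (c), the factor cut out by our idempotent defines an idempotent in $\pi_0LK(R\wedge b)$. Let
$$
\kappa(\iota)\in\pi_0D(THH(R)\wedge X)
$$
be its trace. This class is natural in the pair $(R,\iota)$, for algebra maps that need not be equivariant.

For $R=\mathcal T$, put $\delta_\iota=(a_{\mathcal T}\wedge1)\kappa(\iota)\in\pi_0D(\mathcal T\wedge X)$. These idempotents have the stated properties by construction. It remains to show that they are fixed by $\varphi$. Indeed, $\overline K(B)$ is the equalizer of $1$ and $\varphi$ on $D(\mathcal T\wedge X)$. The functor of idempotents is corepresented by $\mathbb S\times\mathbb S$, so it preserves this equalizer.

Write $\mathcal T'=\mathcal T^{tC_p}$, and let $\lambda\colon\mathcal T'\wedge X\to(\mathcal T\wedge X)^{tC_p}$ be the map induced by $\varphi_X$. The universal property of $THH(\mathcal T)$ gives equivariant homotopies
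$$
c\circ a_{\mathcal T}\simeq a_{\mathcal T'}\circ THH(c),\qquad
a_{\mathcal T}^{tC_p}\circ\varphi_{THH(\mathcal T)}\simeq a_{\mathcal T'}\circ THH(\psi).
$$
The first shows that
$$
\varphi_{\mathcal T\wedge X}(\delta_\iota)=\lambda(a_{\mathcal T'}\wedge1)\kappa(c\iota).
$$
The class $\kappa(\iota)$ comes from $TC(\mathcal T\wedge b)$, so its images under $\mathrm{can}$ and the Frobenius agree. The second homotopy then shows that
$$
\mathrm{can}(\delta_\iota)=\lambda(a_{\mathcal T'}\wedge1)\kappa(\psi\iota).
$$
The two right-hand sides are equal by proposition 6.1. ∎

For a profinite set $Z=\lim Z_i$ and a $K(h)$-local spectrum $Y$, put $\operatorname{Cont}(Z,Y)=L\operatorname{colim}_i\prod_{Z_i}Y$.

**Theorem 6.3.** *For every $\mathbb S$-algebra $R$ and every closed subgroup $U\subset\mathbb G_n$, the idempotents $\delta_\iota$ induce a $\Pi$-equivariant equivalence*
$$
\operatorname{Cont}\bigl(\mathcal J/U,\overline K(R)\bigr)\simeq\overline K(R\wedge E_n^{hU}).
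$$
*In particular $\overline K(E_n)\simeq\operatorname{Cont}(\mathcal J,E_{n+1})$ as commutative $\mathbb S$-algebras.*

*Proof.* By theorem 5.3 we may take $R$ connective. First let $U=N$ be open and normal, with $B$ and $Q$ as above. We construct a transfer.

Let $B'$ be $L_{K(n)}\mathbb S$ or $B$. Regard the dualizable $K(n)$-local $B'$-modules as an additive category, enriched in connective spectra, and let $X(B')$ be its topological Hochschild homology. Additive functors induce cyclotomic maps, direct sums of functors induce sums of maps, and biadditive functors induce pairings.

The spectrum $X(B')$ is a filtered colimit of spectra $THH(\tau_{\ge0}\operatorname{End}_{B'}(B'\vee M))$ with $M$ dualizable. By dualizability, the projection onto $B'$ satisfies the hypothesis of corollary 5.2(3). This remains true after smashing with $R$. Together with theorem 5.3, this gives
$$
S\bigl(THH(R)\wedge X(B')\bigr)\simeq\overline K(R\wedge B').
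$$

Extension and restriction of scalars therefore give maps
$$
\operatorname{ind}\colon\pi_*\overline K(R)\rightleftarrows\pi_*\overline K(R\wedge B)\colon\operatorname{tr}.
$$
The Galois condition gives $\operatorname{ind}\circ\operatorname{tr}=\sum_{g\in Q}g$. Fix one of the idempotents $\delta=\delta_\iota$. The projection formula gives $\operatorname{tr}(\delta\cdot\operatorname{ind}z)=\operatorname{tr}(\delta)\cdot z$, where $\operatorname{tr}(\delta)\in\pi_0\overline K(\mathbb S)=\pi_0E$.

Consider the map $\sigma\colon\pi_*\overline K(R)\to\delta\cdot\pi_*\overline K(R\wedge B)$ given by $\sigma(z)=\delta\cdot\operatorname{ind}z$. The $Q$-translates of $\delta$ are orthogonal, so $\sigma\circ\operatorname{tr}$ is the identity on the target. The composite $\operatorname{tr}\circ\,\sigma$ is multiplication by $\operatorname{tr}(\delta)$. Taking $R=\mathbb S$, we see that $\operatorname{tr}(\delta)$ is an idempotent in $\pi_0E$, so it is $0$ or $1$.

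If it were $0$, then $\delta$ and all its translates would vanish, and so would $\overline K(B)$. But there are ring maps
$$
\overline K(B)\xrightarrow{\ \iota\ }\overline K(L_{K(n)}\mathcal T)\simeq\overline K(\mathcal T)\to D(\mathcal T\wedge THH(\mathcal T))\to D(\mathcal T),
$$
and $D(\mathcal T)\ne0$ by lemma 3.3. Hence $\operatorname{tr}(\delta)=1$ and $\sigma$ is an isomorphism. Summing over $\iota$ proves the theorem for $U=N$.

Next let $U$ be open, and choose an open normal $N\subset U$. We must show that
$$
\overline K(R\wedge E_n^{hU})\to\overline K(R\wedge B)^{h(U/N)}
$$
is an equivalence. By the case just proved, replacing $R$ by $R\wedge B$ replaces this map by a finite nonempty product of copies of itself. But $B\wedge E_n^{hU}\to B\wedge B$ is $K(n)$-locally the map $\prod_{\mathbb G_n/U}B\to\prod_QB$. So the claim follows because $\overline K$ preserves finite products.

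For closed $U$, pass to the colimit, using $E_n^{hU}\simeq L_{K(n)}\operatorname{colim}_NE_n^{hUN}$ [DH04] and theorem 5.3. ∎

## 7. Galois forms of elliptic cohomology

By theorems 3.5 and 6.3, each $\overline K{}^{j}(E_n^{hU})$ is the Lubin–Tate spectrum of $\operatorname{Cont}(\Pi^j\times\mathcal J/U,k)$. The cosimplicial structure is determined by the underlying pairs, so it is the one given by the action of $\Pi$. Theorem 4.3 now reads
$$
LK(E_n^{hU})\simeq\operatorname{Tot}E\bigl(\operatorname{Cont}(\Pi^\bullet\times\mathcal J/U,k),H_h\bigr). \tag{$\dagger$}
$$
For open $U$, the primitive idempotents of this spectrum correspond to the $\Pi$-orbits in $\mathcal J/U$.

To count these orbits we use the higher cyclotomic extensions $L_{K(r)}\mathbb S[\omega_{p^i}]$ of [CSY24]. They are the $(\mathbb Z/p^i)^\times$-Galois extensions classified by a character $\chi_r\colon\mathbb G_r\to\mathbb Z_p^\times$ that extends the reduced norm, or determinant, on $\mathbb G_r^0$. The cyclotomic redshift theorem [BCSY23, theorem B, in its finite form] gives a multiplicative equivalence
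$$
LK(R[\omega_{p^i}])\simeq LK(R)[\omega_{p^i}]
$$
for $K(n)$-local commutative $R$. The extension has height $n$ on the left and height $h$ on the right.

**Proposition 7.1.** *The homomorphism $\rho$ is surjective. The characters $\chi_n\rho$ and $\chi_h$ of $\Pi$ have the same kernel, and $\rho(G_F)=\ker\chi_n$.*

*Proof.* Let $U_i\subset\mathbb G_n^0$ be the kernel of $\chi_n$ modulo $p^i$. Apply cyclotomic redshift to $R=E_n^{h\mathbb G_n^0}$ and count idempotents in $(\dagger)$. Here we use that a finite Galois extension is dualizable, so that smashing with it commutes with totalization. We find that $\mathcal J/U_i$ has as many $\Pi$-orbits as
$$
\mathcal J/\mathbb G_n^0\times(\mathbb Z/p^i)^\times ,
$$
where $\Pi$ acts on the second factor through $\chi_h$.

By lemma 2.6, $G_F$ acts transitively on the first factor. It acts trivially on the second, where $\Pi$ acts transitively. So there is one orbit, and the closed subgroup $\rho(\Pi)$ maps onto $\mathbb G_n/\bigcap_iU_i$.

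The group $\mathbb G_n$ is the quotient by $p^{\mathbb Z}$ of the units in a central division algebra over $\mathbb Q_p$. By the Nakayama–Matsushima theorem, its commutator subgroup is the norm one subgroup $\bigcap_iU_i$. This lies in $\rho(G_F)$ by lemma 2.6. Hence $\rho$ is surjective.

Now apply cyclotomic redshift to $R=L_{K(n)}\mathbb S$, and adjoin $\omega_{p^i}$ of height $h$ once more to both sides. We find that the actions of $\Pi$ on $(\mathbb Z/p^i)^\times\times(\mathbb Z/p^i)^\times$ through $(\chi_n\rho,\chi_h)$ and through $(\chi_h,\chi_h)$ have equally many orbits. So the image of $(\chi_n\rho,\chi_h)$ has the order of $(\mathbb Z/p^i)^\times$. It maps onto each factor, hence isomorphically onto each.

The two kernels therefore agree. In particular $\rho(G_F)\subset\ker\chi_n$, and lemma 2.6 gives equality. ∎

**Theorem 7.2.** *Let $p$ be any prime, $n\ge1$, and $U\subset\mathbb G_n$ a closed subgroup. Let $R$ be a $K(n+1)$-acyclic commutative $\mathbb S$-algebra with $L_{K(n)}R\simeq E_n^{hU}$. Then there is an equivalence of commutative $\mathbb S$-algebras*
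$$
L_{K(n+1)}K(R)\simeq E_{n+1}^{\,h\rho^{-1}(U)}.
$$
*In particular $L_{K(n+1)}K(E_n)\simeq E_{n+1}^{\,h\ker\rho}$.*

*Proof.* Theorems 4.3 and 5.3 allow us to replace $R$ by $E_n^{hU}$. By proposition 7.1, $\mathcal J/U\cong\Pi/\rho^{-1}(U)$. Restriction to $\rho^{-1}(U)$ and evaluation at the base point map the cosimplicial spectrum in $(\dagger)$ to that of definition 2.1.

After smashing with a finite spectrum of type $h$, this map is an isomorphism on $E_2$-terms, by Shapiro's lemma. So it is an equivalence on the $K(h)$-local totalizations. ∎

We can also read off the Morava $K$-homology of $K(E_n)$. Let $F_\rho/F$ be the Galois extension cut out by $\rho|G_F$. Its group is $\ker\chi_n$, so $F_\rho=F$ when $n=1$.

**Corollary 7.3.** *There are isomorphisms*
$$
(E_{n+1}/\mathfrak m)_iK(E_n)\cong
\begin{cases}
\operatorname{Cont}(\mathbb Z_p^\times,k)& i\text{ even},\\[2pt]
\operatorname{Cont}\bigl(\mathbb Z_p^\times,\ F_\rho/\{a^q-a\mid a\in F_\rho\}\bigr)& i\text{ odd},
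\end{cases}
$$
*where the targets of the functions are discrete.*

*Proof.* Step 1 in the proof of theorem 4.3, with theorem 6.3, gives a spectral sequence for these groups with $E_2$-term $H^*(G_F;\operatorname{Cont}(\mathcal J,k))[u^{\pm1}]$. As a $G_F$-space, $\mathcal J\cong\mathbb Z_p^\times\times\operatorname{Gal}(F_\rho/F)$. By Shapiro's lemma and the Artin–Schreier sequence, the cohomology is concentrated in degrees $0$ and $1$, where it is as displayed. ∎

We now set $n=1$. Then $E_1=KU^\wedge_p=L_{K(1)}ku$, and $\chi_1$ is an isomorphism. Put $S\mathbb G_2=\ker\chi_2$.

For every $p$ there is a supersingular elliptic curve over $\mathbb F_{p^2}$ whose Frobenius is multiplication by $p$ [Wa69, 4.1]. Any isomorphism from its formal group to $H_2$ commutes with $[p]$, hence with Frobenius, and is therefore defined over $\mathbb F_{p^2}$. By the Serre–Tate theorem, $E_2$ is the elliptic spectrum of the universal deformation of this curve.

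**Theorem 7.4.** *Let $p$ be any prime. Let $\Gamma$ be the profinite group of automorphisms of an algebraic closure of $\mathbb F_{p^2}((x))$ that extend an element of $S\mathbb G_2$. Then*
$$
L_{K(2)}K(\mathcal V)\simeq L_{K(2)}K(ku)\simeq E_2^{h\Gamma}.
$$
*The second equivalence is one of commutative $\mathbb S$-algebras. For a finite CW complex $X$ there is a natural, conditionally convergent spectral sequence*
$$
H^s_c\bigl(\Gamma;E_2^{\,t}(X)\bigr)\Longrightarrow\bigl(L_{K(2)}K(\mathcal V)\bigr)^{s+t}(X)
$$
*from the elliptic cohomology of $X$ to the $K(2)$-local theory of two-vector bundles over $X$.*

*Proof.* The first equivalence comes from [BDRR11] and [Os12]. By proposition 7.1, $\ker\rho=\Gamma$. Apply theorem 7.2 with $R=ku$ and $U=1$. The spectral sequence is obtained by mapping $X$ into the cosimplicial spectrum of definition 2.1. ∎

**Remark 7.5.** For the Adams summand $\ell$ at an odd prime, the group is $\rho^{-1}(\mu_{p-1})$. For $p\ge5$, the groups $V(1)_*K(\ell^\wedge_p)$ computed in [AR02] agree in high degrees with those of the $K(2)$-localization [HRW22]. In those degrees they are therefore the abutment of a Galois cohomology spectral sequence for this group, with coefficients in $V(1)_*E_2=\mathbb F_{p^2}[u^{\pm1}]$.

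**Remark 7.6.** In the generality of theorem 7.2, the localization $L_{K(n+1)}$ cannot be replaced by $L_{T(n+1)}$. For $n=1$ and suitable open subgroups $U$, the spectrum $L_{T(2)}K(E_1^{hU})$ is not $K(2)$-local [BHLS23].

## References

- [AK26] G. Angelini-Knoll, *Syntomic cohomology of truncated Brown–Peterson spectra*, arXiv:2602.14380.
- [An95] M. Ando, *Isogenies of formal group laws and power operations in the cohomology theories $E_n$*, Duke Math. J. 79 (1995).
- [AR02] C. Ausoni, J. Rognes, *Algebraic K-theory of topological K-theory*, Acta Math. 188 (2002).
- [AR08] C. Ausoni, J. Rognes, *The chromatic red-shift in algebraic K-theory*, Enseign. Math. 54 (2008).
- [Au10] C. Ausoni, *On the algebraic K-theory of the complex K-theory spectrum*, Invent. Math. 180 (2010).
- [B+26] T. Barthel, L. Mann, R. Ray, T. Schlank, A. Senger, J. Weinstein, X. Zhou, *On the chromatic splitting conjecture in coheight 1*, arXiv:2611.27879.
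- [BCSY23] S. Ben-Moshe, S. Carmeli, T. Schlank, L. Yanovski, *Descent and cyclotomic redshift for chromatically localized algebraic K-theory*, arXiv:2309.07123.
- [BDR04] N. Baas, B. Dundas, J. Rognes, *Two-vector bundles and forms of elliptic cohomology*, London Math. Soc. Lecture Note Ser. 308 (2004).
- [BDRR11] N. Baas, B. Dundas, B. Richter, J. Rognes, *Stable bundles over rig categories*, J. Topol. 4 (2011).
- [BHLS23] R. Burklund, J. Hahn, I. Levy, T. Schlank, *K-theoretic counterexamples to Ravenel's telescope conjecture*, arXiv:2310.17459.
- [BM12] A. Blumberg, M. Mandell, *Localization theorems in topological Hochschild homology and topological cyclic homology*, Geom. Topol. 16 (2012).
- [BMS19] B. Bhatt, M. Morrow, P. Scholze, *Topological Hochschild homology and integral p-adic Hodge theory*, Publ. Math. IHÉS 129 (2019).
- [BSY22] R. Burklund, T. Schlank, A. Yuan, *The chromatic Nullstellensatz*, arXiv:2207.09929.
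- [CMM21] D. Clausen, A. Mathew, M. Morrow, *K-theory and topological cyclic homology of henselian pairs*, J. Amer. Math. Soc. 34 (2021).
- [CMNN24] D. Clausen, A. Mathew, N. Naumann, J. Noel, *Descent and vanishing in chromatic algebraic K-theory via group actions*, Ann. Sci. Éc. Norm. Supér. 57 (2024).
- [CSY24] S. Carmeli, T. Schlank, L. Yanovski, *Chromatic cyclotomic extensions*, Geom. Topol. 28 (2024).
- [DH04] E. Devinatz, M. Hopkins, *Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups*, Topology 43 (2004).
- [DR25] S. Devalapurkar, A. Raksit, *THH(Z) and the image of J*, preprint (2025).
- [Gr79] B. Gross, *Ramification in p-adic Lie extensions*, Astérisque 65 (1979).
- [Ho95] M. Hovey, *Bousfield localization functors and Hopkins' chromatic splitting conjecture*, Contemp. Math. 181 (1995).
- [HRW22] J. Hahn, A. Raksit, D. Wilson, *A motivic filtration on the topological cyclic homology of commutative ring spectra*, arXiv:2206.11208.
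- [HW22] J. Hahn, D. Wilson, *Redshift and multiplication for truncated Brown–Peterson spectra*, Ann. of Math. 196 (2022).
- [LM12] A. Lindenstrauss, R. McCarthy, *On the Taylor tower of relative K-theory*, Geom. Topol. 16 (2012).
- [LMMT24] M. Land, A. Mathew, L. Meier, G. Tamme, *Purity in chromatically localized algebraic K-theory*, J. Amer. Math. Soc. 37 (2024).
- [Lu18] J. Lurie, *Elliptic cohomology II: Orientations* (2018).
- [NS18] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).
- [Os12] A. Osorno, *Spectra associated to symmetric monoidal bicategories*, Algebr. Geom. Topol. 12 (2012).
- [Ra92] D. Ravenel, *Nilpotence and periodicity in stable homotopy theory*, Ann. of Math. Stud. 128 (1992).
- [Ro08] J. Rognes, *Galois extensions of structured ring spectra*, Mem. Amer. Math. Soc. 192 (2008).
- [Su84] A. Suslin, *On the K-theory of local fields*, J. Pure Appl. Algebra 34 (1984).
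- [Th85] R. Thomason, *Algebraic K-theory and étale cohomology*, Ann. Sci. Éc. Norm. Supér. 18 (1985).
- [To03] T. Torii, *On degeneration of one-dimensional formal group laws and stable homotopy theory*, Amer. J. Math. 125 (2003).
- [Wa69] W. Waterhouse, *Abelian varieties over finite fields*, Ann. Sci. Éc. Norm. Supér. 2 (1969).
- [Yu26] A. Yuan, *Examples of chromatic redshift in algebraic K-theory*, J. Eur. Math. Soc. 28 (2026).
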